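\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}^2}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\qtq}[1]{\quad\text{#1}\quad}
\let\Re=\undefined\DeclareMathOperator{\Re}{Re}
\let\Im=\undefined\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ran}{ran}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Gibbs dynamics of the integrable spin chain]{Gibbs dynamics of the integrable spin chain: the sharp temperature range and the Kolmogorov property}
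\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the integrable Heisenberg chain of Haldane, Ishimori, and Sklyanin on $\Z$ with Gibbs distributed data. For each inverse temperature $\beta>0$, Angelopoulos, Killip, and Visan constructed a measure-preserving flow, unique under a growth condition.

The Gibbs measures make sense for all $\beta>-\frac12$ and in any magnetic field. We show that a translation-invariant dynamics exists if and only if $\beta>-\frac14$. It is then unique, with no growth condition, and it preserves the measure.

Throughout this range we strengthen invariance to the Kolmogorov property, for every non-trivial space-time translation. In particular, the flow is mixing and the chain returns to equilibrium. The Kolmogorov property also holds for the white noise dynamics of the focusing Ablowitz--Ladik system.
\end{abstract}

\maketitle

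\section{Introduction}

This paper answers two questions about the classical spin chain
\begin{equation}\label{LHM}
\frac{d}{dt}S_n=-S_n\times\bigl(\rho_n^2S_{n+1}+\rho_{n-1}^2S_{n-1}\bigr),
\qquad \rho_n:=\Bigl(\frac{2}{1+S_n\cdot S_{n+1}}\Bigr)^{1/2},
\end{equation}
where $S_n\in\Sph$ and $n\in\Z$. At which temperatures does it have an equilibrium dynamics? And does that dynamics bring a perturbed state back to equilibrium?

The model was found in \cite{Haldane,Ishimori,Sklyanin} and is completely integrable; see \cite{FT}. Its phase space $\Omega$ consists of the configurations in which no two neighbours are antiparallel. By a \emph{solution} we mean a path in $\Omega$ whose coordinates are $C^1$ and satisfy \eqref{LHM}. The energy of a finite interval $\Lambda$ is $H_\Lambda=4\sum\log\rho_n$, summed over the bonds $(n,n+1)$ inside $\Lambda$. We denote the shift by $(\tau S)_n=S_{n+1}$. Densities on $\Sph$ refer to normalized area.

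\begin{definition}[Gibbs measures]
Let $\beta>-\frac12$ and $h\in\R^3$. The kernel
$$
\mathcal K(s,s')=(1+s\cdot s')^{2\beta}e^{h\cdot(s+s')/2}
$$
defines a compact, strongly positive operator on $C(\Sph)$. This operator has a strictly positive eigenfunction $\varphi$, with eigenvalue $Z$. The Gibbs measure $\mu=\mu_{\beta,h}$ is the law of the stationary Markov chain with transition density $\mathcal K(s,s')\varphi(s')/(Z\varphi(s))$.
\end{definition}

For $\beta\le-\frac12$ the Boltzmann weight is not integrable. We write $\E$ for integration against $\mu$ and record three consequences of the definition. First, $\mu$ is mixing under $\tau$, because the two-step transition density is bounded below. Second, the marginal on an interval $\Lambda$ has a density
\begin{equation}\label{G1}
p_\Lambda(S)\asymp c_\Lambda\exp\Bigl\{-\beta H_\Lambda+\sum_{n\in\Lambda}h\cdot S_n\Bigr\},
\end{equation}
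where $c_\Lambda$ is a constant and the implicit constants do not depend on $\Lambda$. Third, the transition density is comparable to $\rho_n^{-4\beta}$, so for $r\geq1$,
\begin{equation}\label{G2}
\mu\bigl(\rho_n>r\,\big|\,S_m,\ m\le n\bigr)\asymp r^{-\nu},\qtq{where}\nu:=2+4\beta.
\end{equation}

Our starting point is the main theorem of Angelopoulos, Killip, and Visan \cite[Theorem~1.2]{AKV}. It says that for $\beta>0$ and $h=0$, almost every configuration launches a unique global \emph{good} solution and that the resulting flow preserves $\mu$. Good solutions are subject to growth conditions, one of which is
\begin{equation}\label{good}
\int_{-T}^T\sum_n\langle n\rangle^{-q}\rho_n(t)^{2p}\,dt<\infty\quad\text{for some $p>q>1$ and all $T>0$}.
\end{equation}
Whether uniqueness holds without such conditions is left open in \cite[\S5]{AKV}. The proof needs $\nu>2$. It therefore misses infinite temperature, $\beta=0$, which is a standard setting for numerical work on spin transport; see \cite{DKSD,Takeuchi}. Negative temperatures, which correspond to the antiferromagnetic chain, are also discussed in \cite{DKSD}. Flows and invariant measures in infinite volume have since been obtained for other integrable systems, such as KdV \cite{KMV} and the Toda lattice \cite{Aggarwal,KXZ}. We know of no published work that enlarges the range of temperatures for \eqref{LHM}, or that decides whether its flow is ergodic.

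We will use two notions of solution. By \eqref{good}, the first includes all good solutions. The second involves no growth condition.

\begin{definition}
Put $R_N:=\max_{|n|\le N}\rho_n\rho_{n+1}$. A solution is \emph{admissible} if
$$
\int_I R_N(t)\,dt=o(N)\qtq{as}N\to\infty
$$
for each compact interval $I$ on which it is defined. A \emph{homogeneous solution} on $[0,T]$ is a random solution whose law is invariant under $\tau$ and whose initial data has law $\mu$.
\end{definition}

A homogeneous solution need not be a function of its initial data, and nothing is assumed about its law at positive times beyond translation invariance.

Turning to the second question, strong ergodic properties are classical for the ideal gas \cite{VS}, for hard rods \cite{Sinai,AGL}, and for harmonic crystals \cite{LL}. In these systems information escapes to infinity along free trajectories or linear waves. Ergodicity is also known for some discrete-time systems of KdV type \cite{CS}. In a nonlinear integrable lattice one expects solitons to carry the information away. For the Toda lattice, such quasiparticles have been located and tracked using the localized eigenvectors of a self-adjoint Lax matrix \cite{Aggarwal,AN}. The spectral problem attached to \eqref{LHM} is not self-adjoint. We will not try to locate the solitons already present. Instead, we add one and watch it leave.

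Section~\ref{S:2} constructs the flow for $\beta>-\frac14$. The scheme of finite-volume approximation is that of \cite{LLL,Bourgain,AKV}. The gain comes from a distance in which the Lipschitz constant of \eqref{LHM} is $\rho_n\rho_{n+1}$ rather than $\rho_n^2$. We also show there that uniqueness fails among arbitrary solutions, which settles the question from \cite{AKV} mentioned above.

Section~\ref{S:3} treats homogeneous solutions by means of the Lax pair. The threshold has a simple heuristic explanation: solitons of amplitude about $A$ occur with density $A^{-\nu}\log A$ and move at speed $A/\log A$, so their flux tends to zero only if $\nu>1$. The uniqueness proof ends with an argument modelled on Bennewitz's proof of the local Borg--Marchenko theorem \cite{Bennewitz}, applied in the time variable.

Section~\ref{S:4} studies the Darboux transform, which inserts a soliton. The main point is Proposition~\ref{P:ac}: inserting a soliton with random parameters produces a law absolutely continuous with respect to $\mu$. In Section~\ref{S:5} we follow this soliton as $t\to\pm\infty$. This supplies the asymptotic orbits needed for an argument in the manner of Hopf \cite{Hopf}.

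Recall that an invertible measure-preserving map is a \emph{Kolmogorov automorphism} if every non-trivial finite partition has positive entropy under it. Such maps are mixing of all orders and have countable Lebesgue spectrum \cite{Rokhlin}. Our results are as follows.

\begin{theorem}[The sharp range]\label{T:range}
Let $\beta>-\frac12$ and $h\in\R^3$.

\textup{(i)} If $\beta>-\frac14$, then $\mu$-almost every $S$ launches a unique global admissible solution $\Phi_tS$. The flow $\Phi_t$ commutes with $\tau$ and preserves $\mu$. Every homogeneous solution almost surely coincides with $\Phi_tS(0)$.

\textup{(ii)} If $\beta\le-\frac14$, then for every $T>0$ there is no homogeneous solution on $[0,T]$, and $\mu$-almost no $S$ launches an admissible solution on $[0,T]$.
\end{theorem}

\begin{theorem}[The Kolmogorov property]\label{T:K}
Let $\beta>-\frac14$ and $h\in\R^3$. For every $(k,t)\in\Z\times\R$ other than $(0,0)$, the map $\tau^k\Phi_t$ is a Kolmogorov automorphism of $(\Omega,\mu)$. Moreover, for all $f,F\in L^2(\mu)$,
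\begin{equation}\label{mixing}
\E\bigl[f\cdot (F\circ\tau^k\Phi_t)\bigr]\longrightarrow \E f\;\E F\qtq{as}|k|+|t|\to\infty.
\end{equation}
\end{theorem}

Thus every measurable conserved quantity is almost surely constant, and every initial law absolutely continuous with respect to $\mu$ converges weakly to $\mu$ under the flow. Our proof gives no rate in \eqref{mixing}, and we have not been able to decide whether the flow is Bernoulli.

\section{Existence and invariance above the threshold}\label{S:2}

Set $v_n=S_n+S_{n+1}$ and $J_n=\rho_n^2\,S_n\times S_{n+1}$. Then
$$
|v_n|=\frac2{\rho_n},\qquad J_n=4S_n\times\frac{v_n}{|v_n|^2},\qquad |J_n|\le2\rho_n,
$$
and \eqref{LHM} reads
\begin{equation}\label{current}
\dot S_n=J_{n-1}-J_n,\qtq{whence}\dot v_n=J_{n-1}-J_{n+1}.
\end{equation}
We first show that some restriction on solutions is necessary.

\begin{proposition}[Non-uniqueness of general solutions]
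Given a global solution and a non-empty open interval $I$, there is a different global solution that agrees with it at all times outside $I$.
\end{proposition}

\begin{proof}
By stereographic projection, $s'\mapsto 2s\times s'/(1+s\cdot s')$ is a diffeomorphism of $\Sph\setminus\{-s\}$ onto $s^\perp$. Given smooth paths $S_{n-1}$ and $S_n$ that are never antiparallel, the equation $J_n=J_{n-1}-\dot S_n$ therefore determines a smooth path $S_{n+1}$ that is never antiparallel to $S_n$. The same is true towards the left. So any such pair $(S_0,S_1)$ extends uniquely to a solution, by a procedure that is local in time. Since solutions are automatically smooth, it suffices to perturb $S_0$ slightly on a compact subinterval of $I$.
\end{proof}

To compare two configurations $S,\tilde S$, we use
$$
d_n=|S_n-\tilde S_n|+\delta_n,\qtq{where}\delta_n=\frac{|v_n-\tilde v_n|}{|v_n|+|\tilde v_n|}.
$$

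\begin{lemma}\label{L:stab}
Suppose $S$ and $\tilde S$ satisfy \eqref{LHM} at the sites $|n|\le N+1$ on an interval $I\ni0$, and agree at these sites at time zero. If $\int_I(R_N+\tilde R_N)\,dt\le N/100$, then
$$
\sup_{t\in I}d_n(t)\le3\cdot2^{-N/2}\quad\text{for all $|n|\le N/2$}.
$$
\end{lemma}

\begin{proof}
The identity $\bigl|v/|v|^2-\tilde v/|\tilde v|^2\bigr|=|v-\tilde v|/(|v||\tilde v|)$ gives
$$
|J_n-\tilde J_n|\le2(\rho_n+\tilde\rho_n)d_n.
$$
The current $J_n$ does not appear in the equation for $v_n$, and $(|v_n|+|\tilde v_n|)^{-1}\le\frac12\min(\rho_n,\tilde\rho_n)$. Hence, for almost every $t$,
$$
|\dot\delta_n|\le\min(\rho_n,\tilde\rho_n)\sum_\pm(\rho_{n\pm1}+\tilde\rho_{n\pm1})(d_{n\pm1}+d_n).
$$
Together with \eqref{current} and $\rho_n\geq1$, this yields
$$
|\dot d_n|\le8(R_N+\tilde R_N)\max_{|j-n|\le1}d_j\quad\text{for $|n|<N$}.
$$
Iterating $m=N-|n|$ times and using $d_j\le3$, we obtain $d_n\le3(8N/100)^m/m!$. When $m\geq N/2$ this is at most $3\cdot2^{-m}$.
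\end{proof}

Sending $N\to\infty$ shows that an admissible solution is determined by its initial data. The admissible solutions on a given closed interval form a Borel subset of the Polish space of continuous paths in $\Omega$. By the Lusin--Souslin theorem \cite[\S15.A]{Kechris}, their initial data form a Borel set, on which the solution map is Borel. This set is $\tau$-invariant, and the solution map commutes with $\tau$. For the interval $\R$ we call the set $\Omega_*$ and the solution map $\Phi_t$. By uniqueness, $\Phi_t$ is a group of bijections of $\Omega_*$.

\begin{proposition}[Existence and invariance]\label{P:exist}
If $\beta>-\frac14$, then $\mu(\Omega_*)=1$ and $\Phi_t$ preserves $\mu$. Moreover, there is $\kappa\in(0,1)$ such that $\mu$-almost surely,
\begin{equation}\label{data}
R_N\le N^\kappa\quad\text{for all large $N$}.
\end{equation}
\end{proposition}

\begin{proof}
Choose $1<p<\nu$. By \eqref{G2}, $\rho_0\rho_1\in L^p(\mu)$, and so
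\begin{equation}\label{ER}
\E R_N\lesssim N^{1/p}.
\end{equation}
Chebyshev's inequality and the Borel--Cantelli lemma, applied along powers of two, give \eqref{data} for any $\kappa>1/p$.

For $N$ a power of two, let $S^N$ solve \eqref{current} on $\Lambda=[-N-2,N+2]$ with $J_{-N-3}=J_{N+2}=0$. As initial data we take the restriction of one sample of $\mu$. This finite Hamiltonian system conserves $H_\Lambda$, so it is globally solvable. It also conserves the total spin and phase volume. By \eqref{G1}, the law of $S^N(t)$ is at most $C$ times the marginal of $\mu$ on $\Lambda$, with $C$ independent of $N$ and $t$.

By \eqref{ER}, the pair $S^N,S^{2N}$ therefore satisfies the hypotheses of Lemma~\ref{L:stab} on $[-T,T]$, except with probability $O(TN^{1/p-1})$. These probabilities are summable. Since $\delta_n\geq|\rho_n-\tilde\rho_n|/(\rho_n+\tilde\rho_n)$, we deduce that almost surely both $S^N_n$ and $\log\rho^N_n$ converge locally uniformly in time, for every $n$. The limit is a global solution whose law at each time is at most $C\mu$. Another application of \eqref{ER} and Borel--Cantelli shows that it is almost surely admissible.

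Finally, $(\Phi_t)_*\mu$ is a $\tau$-invariant probability measure dominated by $C\mu$. As $\mu$ is ergodic under $\tau$, the two are equal.
\end{proof}

\section{Homogeneous solutions via the Lax pair}\label{S:3}

Using the Pauli matrices, we identify $S_n$ with the rank-one orthogonal projection $P_n=\frac12(1+S_n\cdot\vec\sigma)$ on $\C^2$. As $\tr(P_nP_{n+1})=\rho_n^{-2}$, the matrix
$$
M_n:=\rho_n^2P_{n+1}P_n
$$
is the oblique projection onto $\ran P_{n+1}$ along $\ker P_n$. Its norm is $\rho_n$. We define
$$
L_n(z)=1-P_n+zP_n\qtq{and}V_n(z)=i(z-1)\bigl(M_n^*-z^{-1}M_n\bigr).
$$
The next lemma is the standard zero-curvature representation (cf.\ \cite{FT}), written in a convenient spectral parameter.

\begin{lemma}\label{L:lax}
For any $z\neq0,1$, equation \eqref{LHM} is equivalent to $\dot L_n=V_nL_n-L_nV_{n-1}$.
\end{lemma}

\begin{proof}
We have $M_nP_n=M_n$, $P_nM_{n-1}=M_{n-1}$, and $M_n^*P_n=P_nM_{n-1}^*=P_n$. Thus
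$$
V_nL_n-L_nV_{n-1}=i(z-1)\bigl[(M_{n-1}-M_{n-1}^*)-(M_n-M_n^*)\bigr].
$$
Now use $i(M_n-M_n^*)=\frac12J_n\cdot\vec\sigma$ and \eqref{current}.
\end{proof}

Along any solution, the linear equations
\begin{equation}\label{lin}
\psi_n=L_n(z)\psi_{n-1},\qquad\dot\psi_n=V_n(z)\psi_n
\end{equation}
are therefore compatible. We regard $\psi_n$ as living on the bond $(n,n+1)$, which we call bond $n$. We write $\Psi_n(t;z)$ for the fundamental matrix of the second equation, with $\Psi_n(0;z)=1$. For $0<|z|\le1$,
\begin{equation}\label{trivial}
|z|\,\|\psi_{n-1}\|\le\|\psi_n\|\le\|\psi_{n-1}\|.
\end{equation}

On the unit circle, $L_n$ is unitary and $V_n$ is skew-adjoint. We will use the following \emph{Liouville principle}, which follows by reflection across the circle. Let a matrix function be holomorphic on the closed unit disc. If it is skew-adjoint on the circle, or if it has determinant one and is unitary on the circle, then it is constant.

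To study the first equation in \eqref{lin} at time zero, we fix unit vectors $u_0\in\ran P_0$ and $e_0\in\ker P_0$, depending measurably on $S_0$. There are then unique unit vectors $u_n\in\ran P_n$ and $e_n\in\ker P_n$, and numbers $\alpha_n\in\C$, such that
$$
\rho_nu_{n+1}=u_n+\alpha_ne_n,\qquad\rho_ne_{n+1}=e_n-\bar\alpha_nu_n.
$$
Up to conventions, the $\alpha_n$ are the discrete Hasimoto variables of \cite{Ishimori,AKV}. They satisfy $1+|\alpha_n|^2=\rho_n^2$. If we describe the line through $\psi_n$ as the span of $e_n+m_nu_n$, or as the span of $u_{n+1}+l_ne_{n+1}$, then \eqref{lin} becomes
\begin{equation}\label{ric}
m_{n+1}=z\frac{m_n+\bar\alpha_n}{1-\alpha_nm_n},\qquad l_{n-1}=z\frac{l_n+\alpha_n}{1-\bar\alpha_nl_n}.
\end{equation}

\begin{lemma}\label{L:ric}
Suppose $\rho_n|m_n|\le\frac1{20}$. Then $|z^{-1}m_{n+1}-\bar\alpha_n|\le\rho_n/19$. If also $|z|\rho_n\rho_{n+1}\le\frac1{40}$, then $\rho_{n+1}|m_{n+1}|\le\frac1{20}$. If $\tilde m$ is a second solution of \eqref{ric} with $\rho_n|\tilde m_n|\le\frac1{20}$, then
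$$
\rho_{n+1}|m_{n+1}-\tilde m_{n+1}|\le2|z|\rho_n\rho_{n+1}\cdot\rho_n|m_n-\tilde m_n|.
$$
The same holds for $l$, with $n-1$ and $\alpha_n$ in place of $n+1$ and $\bar\alpha_n$.
\end{lemma}

\begin{proof}
All claims follow from $z^{-1}m_{n+1}-\bar\alpha_n=\rho_n^2m_n/(1-\alpha_nm_n)$ and its analogue for~$l$.
\end{proof}

Now consider a solution on $[0,T]$. We call the bond $n$ \emph{$K$-calm} if $\rho_{n-1},\rho_n,\rho_{n+1}\le K$ throughout $[0,T]$. By continuity, each bond is $K$-calm for some $K$. For the rest of this section, $\omega:=i/z$.

\begin{lemma}\label{L:calm}
There is $C=C(K,T)$ such that the following hold when the bond $n$ is $K$-calm, $|\arg\omega|\le\pi/4$, $|\omega|\geq C$, and $0\le t\le T$.

\textup{(a)} $\|\Psi_n(t)\|\le Ce^{t\Re\omega}$.

\textup{(b)} $\|\Psi_n(T)u\|\geq C^{-1}e^{T\Re\omega}$ for $u=u_n$ and for $u=u_{n+1}$.

\textup{(c)} There is a holomorphic function $m_n^\circ(z)$, independent of $t$, with $\rho_n(0)|m_n^\circ|\le\frac1{20}$ and $\|\Psi_n(t)(e_n+m_n^\circ u_n)\|\le C$.
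\end{lemma}

\begin{proof}
By \eqref{current}, $|\dot S_n|,|\dot S_{n+1}|\le4K$. So $e_n$ and $u_{n+1}$ extend to paths of unit vectors $e(t)\in\ker P_n(t)$ and $u(t)\in\ran P_{n+1}(t)$ with derivatives $O(K)$. Writing $\wedge$ for the determinant of two vectors, we have $|e\wedge u|=1/\rho_n\geq1/K$. Since $V_n=\omega M_n+O(K)$, the coordinates of a solution $\psi_n=xe+yu$ obey
$$
\dot x=O_K(|x|+|y|),\qquad\dot y=\omega y+O_K(|x|+|y|).
$$
This gives (a). For $|\omega|$ large, the cone $21|y|\geq|x|$ is forward invariant, and inside it $\dot y/y=\omega+O_K(1)$. The cone contains $u_{n+1}$ and $u_n=\rho_nu_{n+1}-\alpha_ne_n$, which gives (b).

A non-zero solution with $y(T)=0$ must lie outside the cone on all of $[0,T]$, so it satisfies $\dot x=O_K(|x|)$. Its initial direction $\Psi_n(T;z)^{-1}\ker P_n(T)$ is holomorphic in $z$. The coordinate $m_n^\circ$ of this direction satisfies $\rho_n|m_n^\circ|\le|y|/(|x|-|y|)\le\frac1{20}$ at time zero. This gives (c).
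\end{proof}

\begin{proposition}[Non-existence]\label{P:non}
If $\beta\le-\frac14$, there is no homogeneous solution on any interval $[0,T]$ with $T>0$.
\end{proposition}

\begin{proof}
Suppose there is one. We will trap a large soliton between two calm bonds.

\textbf{Step 1: an event of positive probability.} Let $\delta<T/6$ be small and positive, let $A$ be large, and put
$$
q=A^{-\nu}\log A,\qquad N=\lfloor\delta/q\rfloor.
$$
For $1\le j\le N-2$, let $E_j$ be the event that at time zero
$$
A^{1/3}\le|\alpha_j|\le A^{2/3},\quad A\le|\alpha_j\alpha_{j+1}|\le2A,\quad|\arg(i\bar\alpha_j\alpha_{j+1})|\le\tfrac\pi{12},\quad\rho_{j-1},\rho_{j+2}\le2.
$$
Let $E_j^*$ be the event that, in addition, $\rho_n\rho_{n+1}\le A/60$ for all $0\le n<N$ other than $n=j$. The events $E^*_j$ are disjoint.

For $n\geq0$, the conditional density of $\alpha_n$ given $(S_m)_{m\le n}$ is comparable to $\langle\alpha_n\rangle^{-2-\nu}$. Consequently,
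$$
\mu(E_j)\asymp\int_{A^{1/3}}^{A^{2/3}}s^{-1-\nu}(A/s)^{-\nu}\,ds\asymp q,
$$
while $\mu(E_j\cap\{\rho_n\rho_{n+1}>A/60\})\lesssim q^2$ if $|n-j|\geq2$. If $|n-j|=1$, this last event is empty for large $A$. Fixing $\delta$ small enough, we get $\mu(\bigcup E^*_j)\gtrsim\delta$ for all large $A$.

By homogeneity, the probability that a bond is $K$-calm does not depend on the bond, and it tends to one as $K\to\infty$. So there is a $K$, independent of $A$, such that with positive probability some $E_j^*$ occurs and the bonds $0$ and $N$ are both $K$-calm. Fix such a solution.

\textbf{Step 2: an eigenvalue.} Let $z_0=1/(\bar\alpha_j\alpha_{j+1})$. On the disc $|z/z_0-1|\le\frac12$ we have $|\arg\omega|\le\pi/4$ and $\frac23A\le|\omega|\le4A$. Solve \eqref{ric} forward from $m_0=m_0^\circ(z)$ and backward from $l_N=0$. By Lemma~\ref{L:ric}, $m_{j+1}$ and $l_j$ are holomorphic on this disc, and
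$$
z^{-1}m_{j+1}l_j=\frac z{z_0}\bigl(1+\epsilon(z)\bigr)\qtq{with}|\epsilon(z)|\le\tfrac15.
$$
By Rouch\'e's theorem, $m_{j+1}l_j=z$ at some point of the disc. This is the condition for the two solutions of \eqref{ric} to describe the same line. At this point, \eqref{lin} has a solution with $\psi_0(0)=e_0+m_0^\circ u_0$ and with $\psi_N(0)$ parallel to $u_{N+1}$.

\textbf{Step 3: the contradiction.} By Lemma~\ref{L:calm} and \eqref{trivial},
$$
C^{-1}e^{T\Re\omega}|z|^N\le\|\psi_N(T)\|\le\|\psi_0(T)\|\le C.
$$
Therefore $TA/3\le N\log(4A)+2\log C\le2\delta A^\nu+2\log C$. As $\nu\le1$ and $\delta<T/6$, this fails for large $A$.
\end{proof}

\begin{proposition}[Uniqueness of homogeneous solutions]\label{P:uniq}
If $\beta>-\frac14$, then any homogeneous solution $S(t)$ on $[0,T]$ almost surely agrees with $\tilde S(t):=\Phi_tS(0)$.
\end{proposition}

\begin{proof}
Let $c=(1-\kappa)/9$, with $\kappa$ as in \eqref{data}. It suffices to prove agreement on $[0,cT]$. Indeed, $S(cT)$ then has law $\mu$, so we may restart the argument and exhaust $[0,T)$.

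The law of the pair $(S,\tilde S)$ is $\tau$-invariant. By the ergodic theorem, there is almost surely a $K$ such that the bonds that are $K$-calm for both solutions include $0$ and have positive density on each half-line. Fix such a sample, with \eqref{data} holding at time zero. Implicit constants below may depend on it.

Let $|\arg\omega|\le\pi/4$ with $|\omega|$ large. Choose a bond $-N$, calm for both solutions, with
$$
\tfrac18T|\omega|\le N\log|\omega|\le\tfrac14T|\omega|.
$$
Solve \eqref{ric} forward from $m_{-N}=m^\circ_{-N}$ and from $\tilde m_{-N}=\tilde m^\circ_{-N}$. The two recursions have the same coefficients, so Lemma~\ref{L:ric} and \eqref{data} give
$$
|m_0|,|\tilde m_0|\le\tfrac1{20}\qtq{and}|m_0-\tilde m_0|\le(2|\omega|^{\kappa-1})^N\le e^{-cT|\omega|}.
$$
Next, \eqref{trivial} and Lemma~\ref{L:calm}(c) at the bond $-N$ show that $\|\Psi_0(T)(e_0+m_0u_0)\|\lesssim|\omega|^N$. Parts (b) and (c) of that lemma at the bond $0$ then yield
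$$
|m_0-m_0^\circ|\lesssim|\omega|^Ne^{-T\Re\omega}\le e^{-T|\omega|/4}.
$$
The same holds for $\tilde S$. Hence $|m_0^\circ-\tilde m_0^\circ|\lesssim e^{-cT|\omega|}$.

Fix $t\in[0,cT]$ and let $Y$ be the matrix with columns $e_0+m_0^\circ u_0$ and $e^{-\omega t}u_0$. By Lemma~\ref{L:calm} and the last estimate, both $\Psi_0(t)Y$ and $\tilde\Psi_0(t)Y$ are bounded. Since $\tr V_0=\omega+i(z-2)$, their determinants are equal and bounded away from zero. So
$$
X(z):=\tilde\Psi_0(t;z)\Psi_0(t;z)^{-1}
$$
has determinant one and stays bounded as $\omega\to\infty$ in the sector $|\arg\omega|\le\pi/4$.

The reflection $S_n\mapsto S_{1-n}$ preserves \eqref{LHM} and the properties of the sample used above. It replaces $V_0(z)$ by $-V_0(\bar z)^*$, and so $X(z)$ by $(X(\bar z)^*)^{-1}$. Thus $X$ is also bounded at infinity in the opposite sector. Moreover, $X$ is holomorphic for $z\neq0$ and $\log\|X\|\lesssim|\omega|$ for large $\omega$. The Phragm\'en--Lindel\"of theorem bounds $X$ in the two remaining sectors, so the singularity at $z=0$ is removable.

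By the Liouville principle, $X\equiv X(1)=1$. It follows that $V_0=\tilde V_0$, and so $M_0=\tilde M_0$ and $S_0=\tilde S_0$, on $[0,cT]$. By translation invariance, the same holds almost surely at every site.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:range}]
Part (i) follows from Lemma~\ref{L:stab} and Propositions~\ref{P:exist} and~\ref{P:uniq}. The first claim of (ii) is Proposition~\ref{P:non}. The data that launch an admissible solution on $[0,T]$ form a $\tau$-invariant Borel set, which has measure zero or one. If it had measure one, these solutions would constitute a homogeneous solution.
\end{proof}

\section{The Darboux transform and the Gibbs measure}\label{S:4}

Fix $S\in\Omega$, a parameter $0<|w|<1$, and a rank-one orthogonal projection $Q$, which we also regard as a point of $\Sph$. Let $\psi_0$ be a unit vector in $\ran Q$ and solve $\psi_n=L_n(w)\psi_{n-1}$. Let $Q_n$ be the orthogonal projection onto $\psi_n$ and put
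$$
\theta_n=\|\psi_n\|^2/\|\psi_{n-1}\|^2\in[\,|w|^2,1].
$$
Applying $L_{n+1}(w)$ and $L_n(w)^{-1}$ to $\psi_n$, we find
\begin{equation}\label{theta}
\theta_{n+1}=1-(1-|w|^2)\tr(P_{n+1}Q_n),\qquad\frac{|w|^2}{\theta_n}=|w|^2+(1-|w|^2)\tr(P_nQ_n).
\end{equation}
Finally, set
$$
G_n(z)=1-Q_n+b(z)Q_n,\qquad b(z)=\frac{(z-w)(1-\bar w)}{(1-\bar wz)(1-w)}.
$$
The next lemma is an instance of the classical dressing method \cite{FT}; the two-spin maps in part (c) are of the type studied in \cite{KP}. Primes will always denote transformed quantities.

\begin{lemma}[Darboux transform]\label{L:darboux}
There is a unique $S'=:\D_{w,Q}S\in\Omega$ such that
\begin{equation}\label{refac}
G_n(z)L_n(z)=L_n'(z)G_{n-1}(z)\quad\text{for all $n$ and $z$}.
\end{equation}
It has the following properties.

\textup{(a)} $\ker P_n'=G_n(0)\ker P_n$, $\ \ran P'_{n+1}=G_n(0)\ran P_{n+1}$, and $\ker Q_n=L'_n(w)\ker Q_{n-1}$.

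\textup{(b)} $(\rho_n')^2=\rho_n^2\theta_{n+1}/\theta_n$. Moreover, $p_\Lambda(S')\asymp p_\Lambda(S)$, uniformly in $\Lambda$, $S$, and $Q$, and locally uniformly in $w$.

\textup{(c)} The maps $(P_n,Q_{n-1})\mapsto(P'_n,Q_n)$ and $(P_n,Q_n)\mapsto(P_n',Q_{n-1})$ are volume-preserving diffeomorphisms of $\Sph\times\Sph$.

\textup{(d)} If $S(t)$ is an admissible solution and $\psi_n(t)$ solves both equations \eqref{lin} at $z=w$, then $S'(t)$ is an admissible solution.
\end{lemma}

\begin{proof}
The function $F=G_nL_nG_{n-1}^{-1}$ is holomorphic on the closed unit disc, because its residue at $w$ is a multiple of $(1-Q_n)L_n(w)Q_{n-1}=0$. It is unitary on the circle, with $F(1)=1$ and $\det F=z$. In particular, $F(0)$ has rank one. Let $P'_n$ be the orthogonal projection with kernel $\ran F(0)$. The Liouville principle applies to $(L_n')^{-1}F$ and gives \eqref{refac}. Evaluating \eqref{refac} at $z=0$ and $z=w$ gives (a). It follows that $S'\in\Omega$ and $M_n'=G_n(0)M_nG_n(0)^{-1}$.

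For (b), recall that $1/\rho_n=|e_n\wedge u_{n+1}|$. By \eqref{theta},
$$
\|G_n(0)e_n\|^2=|w|^2/\theta_n,\qquad\|G_n(0)u_{n+1}\|^2=\theta_{n+1},\qquad|\det G_n(0)|=|w|.
$$
With (a), this proves the formula for $\rho_n'$. Differentiating \eqref{refac} at $z=1$ gives $P_n'-P_n=\partial_zb(1)(Q_n-Q_{n-1})$. So the changes in energy and in total spin on $\Lambda$ both telescope, and we conclude by \eqref{G1}.

For (c), take traces in \eqref{refac} and in $L_nG_{n-1}^{-1}=G_n^{-1}L'_n$. This gives
$$
\tr(P_nQ_n)=\tr(P_n'Q_{n-1})\qtq{and}\tr(P_nQ_{n-1})=\tr(P_n'Q_n).
$$
Thus both maps preserve the angle between their arguments. They also commute with rotations. They therefore map each $SO(3)$-orbit onto itself, preserving its invariant probability measure, and so they preserve volume. By (a), they are smooth with smooth inverses.

For (d), consider $\hat V_n=(\dot G_n+G_nV_n)G_n^{-1}$. Differentiating $(1-Q_n)\psi_n=0$ in time shows that $\hat V_n$ has no pole at $w$. Its residue at $0$ is $iM_n'$, which is also the residue of $V_n'$. Both $\hat V_n$ and $V_n'$ are skew-adjoint on the circle and vanish at $z=1$. By the Liouville principle, $\hat V_n=V_n'$. Now \eqref{refac} and Lemma~\ref{L:lax} show that $S'$ solves \eqref{LHM}. It is admissible since $\rho'_n\le\rho_n/|w|$.
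\end{proof}

By (a), each spin $(\D_{w,Q}S)_n$ is a Lipschitz function of $Q$, with a constant depending only on $w$ and $n$.

Two choices of $Q$ are distinguished. To find them we use Herman's subharmonicity argument \cite{Herman}. Let
$$
\lambda(z)=\lim_{n\to\infty}\tfrac1n\E\log\|L_n(z)\cdots L_1(z)\|\in[\log|z|,0].
$$
The logarithm here is subharmonic in $z$ and equals $-\sum_{j=1}^{n-1}\log\rho_j$ at $z=0$. So the mean of $-\lambda$ over any disc $|z|<\epsilon\le1$ is at most $\E\log\rho_0$. Put $C_0=8\,\E\log\rho_0$. By Chebyshev's inequality, $\lambda<-C_0$ on at most one eighth of such a disc. Consequently,
$$
\W:=\bigl\{w:\ |w|<e^{-2C_0},\ \ \Im w<-|\Re w|,\ \ \lambda(w)\geq-C_0\bigr\}
$$
has positive area in every neighbourhood of the origin.

For $w\in\W$, the Lyapunov exponents $\lambda(w)$ and $\log|w|-\lambda(w)$ differ by
$$
\gamma(w):=2\lambda(w)-\log|w|\in\bigl(0,\log\tfrac1{|w|}\bigr].
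$$
By Oseledets' theorem \cite{Oseledets}, for almost every $S$ there are solutions $\psi_n^\pm$ of $\psi_n=L_n(w)\psi_{n-1}$, unique up to scalars, with
\begin{equation}\label{osel}
\lim_{|n|\to\infty}\tfrac1n\log\bigl(|w|^{-n/2}\|\psi^\pm_n\|\bigr)=\mp\tfrac12\gamma(w).
\end{equation}
We normalize $\|\psi_0^\pm\|=1$ and write $Q_n^\pm$ and $\theta_n^\pm$ for the associated projections and ratios. These are jointly measurable in $(w,S)$. Define
$$
B_w^\pm S:=\D_{w,Q_0^\pm}S.
$$
The invariance in the next proposition is related to Burke's theorem; compare \cite{CS}.

\begin{proposition}\label{P:B}
For $w\in\W$, the maps $B_w^\pm$ preserve $\mu$. If $f\in L^2(\mu)$ satisfies $f\circ B_w^+=f\circ B_w^-$ along a sequence $w\to0$ in $\W$, then $f$ is constant.
\end{proposition}

\begin{proof}
Let $\Lambda=[1-N,N]$. Perform the Darboux transform with $Q_{-N}$ uniformly distributed and independent of $S$. By Lemma~\ref{L:darboux}(c), the map $(S_\Lambda,Q_{-N})\mapsto(S'_\Lambda,Q_N)$ preserves volume. By part (b), the law of $S_\Lambda'$ is then at most $C_w$ times the marginal of $\mu$. By \eqref{osel} and stationarity, $Q_0\to Q_0^-$ in probability as $N\to\infty$. Thus $(B_w^-)_*\mu\le C_w\mu$. Since $B^-_w$ commutes with $\tau$, ergodicity gives $(B_w^-)_*\mu=\mu$. For $B_w^+$ we argue in the same way, starting from a uniformly distributed $Q_N$.

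By \eqref{osel} and the ergodic theorem, the non-negative variables $\log(1/\theta_n^-)$ and $\log(\theta_n^+/|w|^2)$ both have mean $-2\lambda(w)\le2C_0$. Hence $|w|^2/\theta_n^-$ and $\theta_n^+$ tend to zero in probability as $w\to0$ in $\W$. By \eqref{theta}, this means that
\begin{equation}\label{Qlim}
Q_n^-\to1-P_n\qtq{and}Q_n^+\to P_{n+1}\quad\text{in probability}.
\end{equation}
The corresponding matrices $G_n(0)$ tend to $P_n$ and $1-P_{n+1}$, respectively. By Lemma~\ref{L:darboux}(a), $B_w^\pm S\to\tau^{\pm1}S$ in probability. All these maps preserve $\mu$, so approximation by continuous functions gives $f\circ B_w^\pm\to f\circ\tau^{\pm1}$ in $L^2$ for every $f\in L^2$. The hypothesis now forces $f\circ\tau^2=f$. As $\tau$ is mixing, $f$ is constant.
\end{proof}

For any other choice of $Q$, the configuration $\D_{w,Q}S$ resembles $B_w^+S$ far to the left and $B_w^-S$ far to the right, with a soliton in between. To compare its law with $\mu$, we average over $w$. The change of variables below is in the spirit of Kunz and Souillard \cite{KS}. Let $\mathfrak m$ denote the product of area in $w$, normalized area in $Q$, and $\mu$ in $S$.

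\begin{proposition}[Adding a soliton]\label{P:ac}
If $\mu(E)=0$, then $\D_{w,Q}S\notin E$ for $\mathfrak m$-almost every $(w,Q,S)\in\W\times\Sph\times\Omega$.
\end{proposition}

\begin{proof}
We may restrict $w$ to a closed disc $U\subset\{0<|z|<1\}$, on which we fix a square root. Let $\Lambda=[1-N,N]$ and consider the smooth map
$$
\Theta:(w,Q,S_\Lambda)\longmapsto Y:=(S'_\Lambda,Q_{-N},Q_N)
$$
between manifolds of equal dimension. We will bound its Jacobian and its multiplicity uniformly in $N$, on sets that exhaust almost everything.

\textbf{Step 1: the Jacobian.} Let $f_\pm(z;Y)$ be the line at bond $0$ obtained by transporting $\ker Q_{\pm N}$ with the matrices $L_n'(z)$. It is holomorphic in $z$. Given $w$ and $Y$, we can undo the maps of Lemma~\ref{L:darboux}(c), working inward from both ends. This gives a volume-preserving diffeomorphism
$$
(w,Y)\longmapsto\bigl(w,f_-(w;Y),f_+(w;Y),S_\Lambda\bigr).
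$$
The domain of $\Theta$ is identified with the slice $f_-=f_+$, the common value being $\ker Q$.

Fix a point of this slice and a unit vector $\phi_0\in\ker Q$. Give the line through $\phi_0+\zeta\psi_0$ the coordinate $\zeta$; normalized area has density $1/\pi$ at $\zeta=0$. The map
$$
(w,f_-,S_\Lambda,f_+-f_-)\longmapsto(w,Y)\longmapsto(Y,f_+-f_-)
$$
fixes the last coordinate and restricts to $\Theta$ on the slice. At our point, the first arrow preserves volume, and the second replaces $w$ by a holomorphic function of $w$. So the Jacobian of $\Theta$ is $\Delta_N^2/\pi$, where
$$
\Delta_N:=|\partial_zf_+(w;Y)-\partial_zf_-(w;Y)|.
$$

\textbf{Step 2: the limit $N\to\infty$.} Suppose that $w\in\W$, that \eqref{osel} holds, and that $Q\neq Q_0^\pm$. Let $\zeta_\pm(z)$ be the coordinate of the line obtained by transporting $\ker Q_{\pm N}$ to bond $0$ with the original matrices $L_n(z)$. It is finite at $z=w$. Since $G_{\pm N}(z)$ is the identity on $\ker Q_{\pm N}$, \eqref{refac} gives $f_\pm(z)=b(z)\zeta_\pm(z)$. Therefore
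$$
\Delta_N=\frac{|\zeta_+(w)-\zeta_-(w)|}{1-|w|^2}.
$$
The line with coordinate $\zeta_\pm(w)$ is spanned by $\psi_0^\pm-c_\pm\psi_0$, where $c_\pm$ is defined by $Q_{\pm N}\psi^\pm_{\pm N}=c_\pm\psi_{\pm N}$. By \eqref{osel}, $c_\pm\to0$. As $Q_0^+\neq Q_0^-$, it follows that $\Delta_N$ has a positive limit.

Next, put $\hat L_n(z)=z^{-1/2}L_n'(z)$, which has determinant one, and solve $\phi_n=\hat L_n(w)\phi_{n-1}$. If $\eta_n=L_n(w)\eta_{n-1}$ with $\eta_0=\phi_0$, then \eqref{refac} shows that $\phi_n=w^{-n/2}(1-Q_n)\eta_n$. Since $|\eta_n\wedge\psi_n|=|w|^n$, we obtain
$$
\|\phi_n\|=|w|^{n/2}/\|\psi_n\|.
$$
By \eqref{osel}, this decays exponentially in both directions.

Let $\mathcal G_{K,N}$ be the set on which
\begin{equation}\label{GKN}
\Delta_N\geq1/K\qtq{and}\|\phi_n\|\le Ke^{-|n|/K}\ \text{ for all $|n|\le N$}.
\end{equation}
These conditions involve only $(w,Q,S_\Lambda)$. We have just shown that the sets $\mathcal G_K=\bigcap_{N\geq K}\mathcal G_{K,N}$, $K=1,2,\dots$, cover almost all of $(\W\cap U)\times\Sph\times\Omega$.

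\textbf{Step 3: the multiplicity.} If $\tilde\phi_n=\hat L_n(z)\tilde\phi_{n-1}$, then
\begin{equation}\label{wronsk}
\phi_n\wedge\tilde\phi_n-\phi_{n-1}\wedge\tilde\phi_{n-1}=\phi_n\wedge\bigl(\hat L_n(z)-\hat L_n(w)\bigr)\tilde\phi_{n-1}.
\end{equation}
Sum this over $1\le n\le N$ with $\tilde\phi_N=\phi_N$, and over $-N<n\le0$ with $\tilde\phi_{-N}=\phi_{-N}$. Differentiating both sums at $z=w$ and adding, we find
\begin{equation}\label{diag}
\Delta_N=\Bigl|\sum_{n\in\Lambda}\phi_n\wedge\partial_z\hat L_n(w)\phi_{n-1}\Bigr|.
\end{equation}

Now let two distinct points of $\mathcal G_{K,N}$ have the same image $Y$. Denote their parameters by $w,\tilde w$ and their sequences by $\phi,\tilde\phi$. A point is determined by $(w,Y)$, so $w\neq\tilde w$. Both sequences lie in $\ker Q_{\pm N}$ at $n=\pm N$, so summing \eqref{wronsk} over $\Lambda$ yields
\begin{equation}\label{offdiag}
\sum_{n\in\Lambda}\phi_n\wedge\frac{\hat L_n(\tilde w)-\hat L_n(w)}{\tilde w-w}\tilde\phi_{n-1}=0.
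\end{equation}
By \eqref{GKN}, there is $n_0=n_0(K,U)$ such that the terms with $|n|>n_0$ contribute at most $1/(4K)$ to each of the sums in \eqref{diag} and \eqref{offdiag}. The remaining parts of the two sums differ by at most $C(K,U)(|w-\tilde w|+\|\phi_0-\tilde\phi_0\|)$. Since $\Delta_N\geq1/K$, the pairs $(w,\phi_0)$ and $(\tilde w,\tilde\phi_0)$ are separated by a distance depending only on $K$ and $U$. They lie in a fixed compact set. Hence the multiplicity of $\Theta$ on $\mathcal G_{K,N}$ is bounded independently of $N$.

\textbf{Step 4: conclusion.} Let the event $E$ depend on finitely many spins, and take $N\geq K$ so large that these lie in $\Lambda$. By Lemma~\ref{L:darboux}(b), Steps 1 and 3, and the area formula,
\begin{align*}
\mathfrak m\bigl(\mathcal G_K\cap\{S'\in E\}\bigr)
&\lesssim_{K,U}\int_{\mathcal G_{K,N}}1_E(S')\,p_\Lambda(S')\,\Delta_N^2\,dw\,dQ\,dS_\Lambda\\
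&\lesssim_{K,U}\int1_E(S')\,p_\Lambda(S')\,dY=\mu(E).
\end{align*}
By the monotone class theorem, this inequality holds for all Borel sets $E$. Taking the union over $K$ completes the proof.
\end{proof}

\section{The Kolmogorov property for the spin model}\label{S:5}

Throughout this section $\beta>-\frac14$ and $w\in\W$. For $g=\tau^k\Phi_t$ and $S\in\Omega_*$, let $\mathcal T_g(S)$ be the matrix that takes $\psi_0(0)$ to $\psi_k(t)$ for solutions of \eqref{lin} at $z=w$. Write $Q^g$ for the projection onto $\mathcal T_g(S)\ran Q$. Lemma~\ref{L:darboux}(d) and the uniqueness of admissible solutions give
\begin{equation}\label{commute}
g(\D_{w,Q}S)=\D_{w,Q^g}(gS).
\end{equation}

Admissibility implies that $\log\|\Psi_n(t;w)^{\pm1}\|=o(|n|)$. So the flow preserves \eqref{osel}, and $\mathcal T_g$ carries the two distinguished lines of $S$ to those of $gS$. In particular, $g$ commutes with $B_w^\pm$. Moreover,
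$$
a_g(S):=\log\frac{\|\mathcal T_g\psi_0^-\|}{\|\mathcal T_g\psi_0^+\|}\qtq{satisfies}a_{g_1g_2}=a_{g_1}\circ g_2+a_{g_2}.
$$
If $Q\neq Q_0^\pm$, then $\psi_0$ has non-zero components along both $\psi_0^+$ and $\psi_0^-$. Thus $\|Q^g-Q_0^\pm(gS)\|\lesssim e^{\pm a_g(S)}$. Using \eqref{commute} and the Lipschitz dependence of $\D_{w,Q}$ on $Q$, we obtain
\begin{equation}\label{asymp}
\bigl|(g\D_{w,Q}S)_n-(gB_w^\pm S)_n\bigr|\le C(w,Q,S,n)\,e^{\pm a_g(S)},
\end{equation}
with a constant independent of $g$. The next lemma says that the added soliton moves.

\begin{lemma}\label{L:drift}
There is a number $\chi(w)$ such that
$$
\E\bigl|a_{\tau^k\Phi_t}-k\gamma(w)-t\chi(w)\bigr|=o(|k|+|t|)\qtq{as}|k|+|t|\to\infty.
$$
Moreover, $\chi(w)/\gamma(w)\to+\infty$ as $w\to0$ in $\W$.
\end{lemma}

\begin{proof}
We have $|a_\tau|\le\log(1/|w|)$, and $a_{\tau^k}/k\to\gamma(w)$ by \eqref{osel}. From \eqref{lin},
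$$
a_{\Phi_t}=\int_0^tj\circ\Phi_s\,ds,\qtq{where}j=\Re\tr\bigl[V_0(w)(Q_0^--Q_0^+)\bigr].
$$
As $|j|\lesssim\rho_0/|w|$ and $\nu>1$, the function $j$ is integrable. By the ergodic theorem, $a_{\Phi_t}/t$ converges in $L^1$ as $|t|\to\infty$. The difference
$$
a_{\Phi_t}\circ\tau-a_{\Phi_t}=a_\tau\circ\Phi_t-a_\tau
$$
is bounded, so the limit is $\tau$-invariant. It is therefore the constant $\chi(w):=\E j$. The first claim now follows from $a_{\tau^k\Phi_t}=a_{\tau^k}\circ\Phi_t+a_{\Phi_t}$.

By \eqref{Qlim} and dominated convergence, as $w\to0$ in $\W$,
$$
w\,\E\tr\bigl[V_0(w)(Q_0^--Q_0^+)\bigr]\to i\,\E\tr\bigl[M_0(1-P_0-P_1)\bigr]=-i.
$$
So $\chi(w)=\Im(1/w)+o(1/|w|)$. On $\W$ we have $\Im(1/w)\geq1/(\sqrt2|w|)$, whereas $0<\gamma(w)\le\log(1/|w|)$.
\end{proof}

We need two facts from entropy theory; see \cite{RS} and \cite[\S\S11--13]{Rokhlin}. Let $g$ be an automorphism of a standard probability space and $\xi$ a finite-valued measurable function.

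(K1) The tail $\sigma$-algebras of the process $(\xi\circ g^m)_{m\in\Z}$ at $m=+\infty$ and at $m=-\infty$ agree modulo null sets. If they are trivial, the factor generated by this process is Kolmogorov.

(K2) If an increasing sequence of Kolmogorov factors generates the whole $\sigma$-algebra, then $g$ is Kolmogorov.

\begin{proof}[Proof of Theorem~\ref{T:K}]
\textbf{Step 1: the Kolmogorov property.} Let $g=\tau^k\Phi_t$. Replacing $g$ by its inverse if necessary, we may assume by Lemma~\ref{L:drift} that $k\gamma(w)+t\chi(w)>0$ on $\W_0:=\W\cap\{|w|<\epsilon\}$, for some $\epsilon>0$. For $w\in\W_0$, Birkhoff's theorem and the same lemma give
\begin{equation}\label{speed}
\tfrac1m\,a_{g^m}\to k\gamma(w)+t\chi(w)>0\quad\text{almost surely as $|m|\to\infty$}.
\end{equation}

Let $\xi$ record the signs of finitely many functions of the form $S_n\cdot e$, with $n\in\Z$ and $e\in\Sph$. An increasing sequence of such partitions generates the Borel sets. By (K1) and (K2), it suffices to show that any event $E$ in the tail of $(\xi\circ g^m)$ at $+\infty$ is trivial. By (K1), there is an event $E'$ in the tail at $-\infty$ with $\mu(E\triangle E')=0$.

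Each configuration $g^mB_w^\pm S$ has law $\mu$, and a single spin has a bounded density. By Borel--Cantelli, almost surely $|(g^mB_w^\pm S)_n\cdot e|\geq m^{-2}$ for all large $|m|$ and each pair $(n,e)$ used in $\xi$. Comparing with \eqref{asymp} and \eqref{speed}, we see that for almost every $(Q,S)$,
$$
\xi(g^m\D_{w,Q}S)=\xi(g^mB_w^-S)\qtq{and}\xi(g^{-m}\D_{w,Q}S)=\xi(g^{-m}B_w^+S)
$$
for all large positive $m$. Consequently, for almost every $w\in\W_0$ and almost every $(Q,S)$,
$$
1_E(B_w^-S)=1_E(\D_{w,Q}S)=1_{E'}(\D_{w,Q}S)=1_{E'}(B_w^+S)=1_E(B_w^+S).
$$
The second equality is Proposition~\ref{P:ac}, and the last holds because $B_w^+$ preserves $\mu$. Since $\W_0$ has positive area in every neighbourhood of $0$, Proposition~\ref{P:B} shows that $1_E$ is constant.

\textbf{Step 2: space-time mixing.} We use the version of Hopf's argument for weak limits due to Coud\`ene \cite{Coudene}. Let $g_m=\tau^{k_m}\Phi_{t_m}$ with $|k_m|+|t_m|\to\infty$. After passing to a subsequence, we may assume that the directions of $(k_m,t_m)$ converge and that the unitary operators $F\mapsto F\circ g_m$ converge weakly to an operator $W$. This operator preserves means. To prove \eqref{mixing}, it suffices to show that its range consists of constants.

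The unitaries commute with one another and with their adjoints, so $W$ is normal. Thus $W$ and $W^*$ have the same kernel, and their ranges have the same closure $\mathcal H$. In particular, we are free to replace all $g_m$ by their inverses. By Lemma~\ref{L:drift}, we may then choose $\W_0$ as above so that for $w\in\W_0$,
$$
a_{g_m}\to+\infty\qtq{and}a_{g_m^{-1}}\to-\infty\quad\text{in probability}.
$$

Let $F$ be continuous on $(\Sph)^\Z$. By \eqref{asymp},
$$
F(g_m\D_{w,Q}S)-F(g_mB_w^-S)\to0
$$
in $\mathfrak m$-measure on $\W_0\times\Sph\times\Omega$. Also, $F\circ g_m\to WF$ weak-$*$ in $L^\infty(\mu)$. Weak-$*$ convergence survives composition with the maps $\D$ and $B^-$, since both send $\mathfrak m$ to measures absolutely continuous with respect to $\mu$. Hence $(WF)\circ\D=(WF)\circ B^-$ almost everywhere. Using $g_m^{-1}$ instead, we get $(W^*F)\circ\D=(W^*F)\circ B^+$.

By absolute continuity, both identities persist under $L^2(\mu)$ limits. So every $f\in\mathcal H$ satisfies $f\circ B_w^-=f\circ B_w^+$ for almost every $w\in\W_0$. By Proposition~\ref{P:B}, $f$ is constant.
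\end{proof}

We close by transferring the Kolmogorov property to the focusing Ablowitz--Ladik system
$$
i\dot\alpha_n=-(1+|\alpha_n|^2)(\alpha_{n+1}+\alpha_{n-1})+2\alpha_n.
$$
For $\beta>0$, \cite[Theorems~4.3 and~4.4]{AKV} provide a flow that preserves white noise, that is, the product measure with one-site density proportional to $(1+|\alpha|^2)^{-2-2\beta}$. This flow commutes with the shift and with phase rotations. By \cite[Proposition~3.1, Theorem~3.4, and \S5]{AKV}, its quotient by phase rotations is a factor of $(\Omega,\mu_{\beta,0},\Phi_t)$.

\begin{corollary}[The Kolmogorov property for Ablowitz--Ladik]
For $\beta>0$ and $t\neq0$, the time-$t$ map of the white noise dynamics is a Kolmogorov automorphism.
\end{corollary}

\begin{proof}
Let $\Pi$ be the largest factor of zero entropy. It is invariant under the shift and under phase rotations. So $L^2(\Pi)$ is spanned by bounded functions satisfying $f(e^{i\theta}\alpha)=e^{i\ell\theta}f(\alpha)$ for some $\ell\in\Z$. For such an $f$, both $|f|^2$ and $(f\circ\tau)\bar f$ are $\Pi$-measurable and phase invariant. By Theorem~\ref{T:K}, they are constant. Thus $f\circ\tau$ is a multiple of $f$. Since the shift is mixing, $f$ is constant.
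\end{proof}

\begin{thebibliography}{99}

\bibitem{Aggarwal} A. Aggarwal, Asymptotic scattering relation for the Toda lattice. Preprint, 2025.

\bibitem{AN} A. Aggarwal and M. Nicoletti, Hydrodynamic limit of the Toda lattice. Preprint \texttt{arXiv:2611.23805}.

\bibitem{AGL} M. Aizenman, S. Goldstein, and J. L. Lebowitz, Ergodic properties of an infinite one dimensional hard rod system. Comm. Math. Phys. \textbf{39} (1975), 289--301.

\bibitem{AKV} Y. Angelopoulos, R. Killip, and M. Visan, Invariant measures for integrable spin chains and an integrable discrete nonlinear Schr\"odinger equation. SIAM J. Math. Anal. \textbf{52} (2020), 135--163. Numbering follows \texttt{arXiv:1807.08801}.

\bibitem{Bennewitz} C. Bennewitz, A proof of the local Borg--Marchenko theorem. Comm. Math. Phys. \textbf{218} (2001), 131--132.

\bibitem{Bourgain} J. Bourgain, Invariant measures for NLS in infinite volume. Comm. Math. Phys. \textbf{210} (2000), 605--620.

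\bibitem{Coudene} Y. Coud\`ene, On invariant distributions and mixing. Ergodic Theory Dynam. Systems \textbf{27} (2007), 109--112.

\bibitem{CS} D. A. Croydon and M. Sasada, Detailed balance and invariant measures for discrete KdV- and Toda-type systems. Preprint \texttt{arXiv:2007.06203}.

\bibitem{DKSD} A. Das, M. Kulkarni, H. Spohn, and A. Dhar, Kardar--Parisi--Zhang scaling for an integrable lattice Landau--Lifshitz spin chain. Phys. Rev. E \textbf{100} (2019), 042116.

\bibitem{FT} L. D. Faddeev and L. A. Takhtajan, \emph{Hamiltonian methods in the theory of solitons.} Springer, Berlin, 2007.

\bibitem{Haldane} F. D. M. Haldane, Excitation spectrum of a generalised Heisenberg ferromagnetic spin chain with arbitrary spin. J. Phys. C \textbf{15} (1982), L1309--L1312.

\bibitem{Herman} M. R. Herman, Une m\'ethode pour minorer les exposants de Lyapounov et quelques exemples montrant le caract\`ere local d'un th\'eor\`eme d'Arnold et de Moser sur le tore de dimension 2. Comment. Math. Helv. \textbf{58} (1983), 453--502.

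\bibitem{Hopf} E. Hopf, Statistik der geod\"atischen Linien in Mannigfaltigkeiten negativer Kr\"ummung. Ber. Verh. S\"achs. Akad. Wiss. Leipzig \textbf{91} (1939), 261--304.

\bibitem{Ishimori} Y. Ishimori, An integrable classical spin chain. J. Phys. Soc. Jpn. \textbf{51} (1982), 3417--3418.

\bibitem{Kechris} A. S. Kechris, \emph{Classical descriptive set theory.} Springer, New York, 1995.

\bibitem{KMV} R. Killip, J. Murphy, and M. Visan, Invariance of white noise for KdV on the line. Invent. Math. \textbf{222} (2020), 203--282.

\bibitem{KXZ} S. Kotani, J. Xu, and S. Zhang, Toda flow with unbounded initial data. Preprint \texttt{arXiv:2604.05434}.

\bibitem{KP} \v Z. Krajnik and T. Prosen, Kardar--Parisi--Zhang physics in integrable rotationally symmetric dynamics on discrete space-time lattice. J. Stat. Phys. \textbf{179} (2020), 110--130.

\bibitem{KS} H. Kunz and B. Souillard, Sur le spectre des op\'erateurs aux diff\'erences finies al\'eatoires. Comm. Math. Phys. \textbf{78} (1980), 201--246.

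\bibitem{LL} O. E. Lanford and J. L. Lebowitz, Time evolution and ergodic properties of harmonic systems. Lecture Notes in Phys. \textbf{38}, 144--177, Springer, Berlin, 1975.

\bibitem{LLL} O. E. Lanford, J. L. Lebowitz, and E. H. Lieb, Time evolution of infinite anharmonic systems. J. Stat. Phys. \textbf{16} (1977), 453--461.

\bibitem{Oseled、ets_placeholder_removed}\relax
\bibitem{Oseledets} V. I. Oseledets, A multiplicative ergodic theorem. Trans. Moscow Math. Soc. \textbf{19} (1968), 197--231.

\bibitem{Rokhlin} V. A. Rokhlin, Lectures on the entropy theory of measure-preserving transformations. Russian Math. Surveys \textbf{22} (1967), no. 5, 1--52.

\bibitem{RS} V. A. Rokhlin and Ya. G. Sinai, Construction and properties of invariant measurable partitions. Dokl. Akad. Nauk SSSR \textbf{141} (1961), 1038--1041.

\bibitem{Sinai} Ya. G. Sinai, Ergodic properties of a gas of one-dimensional hard rods with an infinite number of degrees of freedom. Funct. Anal. Appl. \textbf{6} (1972), 35--43.

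\bibitem{Sklyanin} E. K. Sklyanin, Some algebraic structures connected with the Yang--Baxter equation. Funct. Anal. Appl. \textbf{16} (1982), 263--270.

\bibitem{Takeuchi} K. A. Takeuchi, K. Takasan, O. Busani, P. L. Ferrari, R. Vasseur, and J. De Nardis, Partial yet definite emergence of the Kardar--Parisi--Zhang class in isotropic spin chains. \texttt{arXiv:2406.07150}.

\bibitem{VS} K. L. Volkovysskii and Ya. G. Sinai, Ergodic properties of an ideal gas with an infinite number of degrees of freedom. Funct. Anal. Appl. \textbf{5} (1971), 185--187.

\end{thebibliography}
\end{document}
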